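\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Cp}{\mathrm{Cap}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf\Large On the polar sets of the nonlinear stochastic heat equation in function space}
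\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which sets of spatial profiles are visited by the solution to a stochastic heat equation with multiplicative space-time white noise. After the Lamperti change of variable, its polar sets are exactly those of the linear equation, including the polar sets that depend on time, even though the laws of the two processes can be mutually singular. This gives an infinite-dimensional version of Kakutani's theorem, in terms of a Gaussian capacity. It also reduces to the Gaussian case every question about the existence of exceptional times for the profile, such as whether the solution or its supremum hits a given set. The result covers the KPZ equation, the stochastic Burgers equation and systems with diagonal noise coefficient. The proof compares the solution, scale by scale, with diffusions that preserve a Gaussian measure and satisfy a sector condition with a small constant.
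\end{abstract}

\noindent{\it Abbreviated title: Polar sets of nonlinear SPDEs}

\section{Introduction and main results}

A set is polar for a stochastic process if the process almost surely never visits it. Kakutani's theorem identifies the polar sets of Brownian motion with the sets of capacity zero. The theory of Dirichlet forms extends this to symmetric Markov processes in infinite dimensions, and hence to the linear stochastic heat equation; see \cite{MR92}. An equation with multiplicative noise has no such structure and, in general, no explicit invariant measure. Its potential theory has been studied mainly through one question: does the range of the random field meet a given set $K\subset\R^d$?

For systems of $d$ linear heat equations, Mueller and Tribe \cite{MT02} proved that points are polar exactly when $d\geq6$. Dalang, Khoshnevisan and E.~Nualart \cite{DKN07} bounded the probability of hitting $K$ from below by its $(d-6)$-dimensional capacity and from above by its $(d-6)$-dimensional Hausdorff measure. Girsanov's theorem carries these results over to equations with a drift. For multiplicative noise, the bounds were obtained in \cite{DKN09} with an arbitrarily small loss in the dimension. Dalang and Pu removed the loss from the lower bound \cite{DP21} and, with the upper bound in view, estimated the density of the supremum of the linear solution \cite{DP18}. Dalang, D.~Nualart and Pu \cite{DNP25} then obtained the sharp Hausdorff measure bound for systems on the line with independent components. In dimension $6$, Dalang, Mueller and Xiao \cite{DMX21} showed that almost every point is polar. For the existence of a density for the supremum of a nonlinear solution, see \cite{KSTZ26}.

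Each of these works recovers one property of the Gaussian solution. We answer the general question behind them: the nonlinear and the linear equation have the same polar sets. This holds for all sets of profiles, and not only for those described by a subset of $\R^d$.

Let $\X$ be either the circle $\R/2\pi\mathbb Z$, or the interval $[0,\pi]$ with Neumann boundary conditions. We consider the system
\begin{align}\label{eq:spde}
\partial_tu_i=\tfrac12\partial_x^2u_i+b_i(u)+\partial_x[\bar b_i(u)]+\sigma_i(u_i)\dot W_i,\qquad i=1,\dots,d,
\end{align}
on $[0,\infty[\,\times\X$, where $d\geq 1$ and the $\dot W_i$ are independent space-time white noises. Our assumptions are local. The set $\cO=\cO_1\times\dots\times\cO_d$ is a product of open intervals, $\sigma_i:\cO_i\to\,]0,\infty[$ is of class $C^3$, and $b,\bar b:\cO\to\R^d$ are locally Lipschitz. In the Neumann case we take $\bar b=0$. For $u_0\in C(\X;\cO)$, the mild solution in the sense of \cite{Wal86} is defined until the time $\zeta\in\,]0,\infty]$ by which it has left every compact subset of $\cO$. We write $u_t=u(t,\cdot)$ and $\cC=C(\X;\R^d)$.

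Choose functions $\Phi_i$ with $\Phi_i'=1/\sigma_i$, let $\Phi=\Phi_1\times\dots\times\Phi_d$, and set
\[
h(t,x)=\Phi(u(t,x)).
\]
Let $v$ solve the linear system $\partial_tv=\frac12\partial_x^2v+\dot W$, with any initial condition in $\cC$. We say that $h$ \emph{hits} a set $A\subset\,]0,\infty[\,\times\cC$ if $(t,h_t)\in A$ for some $t<\zeta$, and that $A$ is \emph{polar} for $h$ if this event has probability zero.

The relevant capacity is defined as follows. Let $\Lambda=1-\partial_x^2$, let $\mu$ be the centered Gaussian measure on $\cC$ with covariance $\Lambda^{-1}$, and let $Z$ be the stationary solution of
\begin{align}\label{eq:Z}
dZ_t=-\tfrac12\Lambda Z_t\,dt+dW_t,\qquad Z_0\sim\mu .
\end{align}
A \emph{family} is a collection $f=(f_t)$ of nonnegative Borel functions in $L^2(\mu)$, indexed by finitely many times. Its \emph{mass} is $\sum_t\int f_t\,d\mu$ and its \emph{energy} is
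\[
\cE(f)=\EE\Big[\Big(\sum_tf_t(Z_t)\Big)^2\Big].
\]
It is \emph{carried by} $G$ if $f_t(z)=0$ whenever $(t,z)\notin G$. With the convention $\sup\emptyset=0$, put
\begin{align*}
\mathrm C(G)&=\sup\{1/\cE(f):\ f\text{ has mass 1 and is carried by }G\},\\
\Cp(A)&=\inf\{\mathrm C(G):\ G\supset A,\ G\text{ open}\}.
\end{align*}
These numbers lie in $[0,1]$ and do not depend on the coefficients of \eqref{eq:spde}.

\begin{theorem}\label{th:main}
Let $A$ be a Borel, or more generally analytic, subset of $]0,\infty[\,\times C(\X;\Phi(\cO))$. For all initial conditions of $u$ and of $v$, the following hold.
\begin{itemize}
\item[(a)] $A$ is polar for $h=\Phi(u)$ if and only if it is polar for $v$.
\item[(b)] If $A$ is compact, then it is polar if and only if $\Cp(A)=0$.
\end{itemize}
\end{theorem}

Over short time intervals the comparison is quantitative. We call the coefficients \emph{regular} if $\cO=\R^d$, if $b$ and $\bar b$ are bounded and Lipschitz, and if $1/\sigma_i$, $\sigma_i$ and the first three derivatives of $\sigma_i$ are bounded.

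\begin{theorem}\label{th:quant}
There is an absolute constant $C$ with the following property. Suppose that the coefficients are regular and that $h_0$ has law $\mu$ and is independent of $W$. For every $q>0$ there is $C_q<\infty$ such that, for all $\tau\in\,]0,1]$ and all compact $A\subset\,]0,\tau]\times\cC$,
\[
C^{-1}\Cp(A)-C_q\tau^q\leq\PP\{h\text{ hits }A\}\leq C\,\Cp(A)+C_q\tau^q .
\]
\end{theorem}

\noindent Both theorems and the two corollaries below are proved in Section \ref{sec:proofs}.

For sets that do not depend on time, a classical capacity can be used. Let $H=L^2(\X;\R^d)$, let $D$ be the gradient in $H$, and let $\mathbb D$ be the corresponding first-order Sobolev space in $L^2(\mu)$. For $G\subset H$ open, set
\[
\mathrm{cap}(G)=\inf\Big\{\int(F^2+\|DF\|^2)\,d\mu:\ F\in\mathbb D,\ F\geq1\ \ \mu\text{-a.e. on }G\Big\},
\]
and extend $\mathrm{cap}$ to all sets by outer regularity.

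\begin{cor}\label{cor:kak}
Let $K$ be a Borel subset of $C(\X;\cO)$.
\begin{itemize}
\item[(a)] $\PP\{u_t\in K\text{ for some }t\in\,]0,\zeta[\,\}>0$ if and only if $\mathrm{cap}(\Phi(K))>0$.
\item[(b)] The Hausdorff dimensions of $\{t\in\,]0,\zeta[\,:u_t\in K\}$ and of $\{t>0:v_t\in\Phi(K)\}$ have the same essential supremum.
\end{itemize}
\end{cor}

When $d=1$, $\cO=\,]0,\infty[$, $\sigma(u)=u$ and $b=\bar b=0$, the process $h=\log u$ solves the KPZ equation. A property of the profile therefore holds almost surely \emph{at all positive times simultaneously} for the KPZ equation if and only if it does so for the Edwards--Wilkinson equation. Finite-dimensional hitting problems are special cases, as in the next statement.

\begin{cor}\label{cor:fd}
Suppose that $\Phi(\cO)=\R^d$. Let $I\subset\,]0,\infty[$, $J\subset\X$ and $K\subset\cO$ be Borel sets.
\begin{itemize}
\item[(a)] $u(I\times J)$ meets $K$ with positive probability if and only if $v(I\times J)$ meets $\Phi(K)$ with positive probability. In particular, each point of $\cO$ is polar for the restriction of $u$ to positive times and interior points of $\X$ if and only if $d\geq6$.
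\item[(b)] With positive probability there are $t>0$ and interior points $x\neq y$ such that $u(t,x)=u(t,y)$ if and only if $d\leq7$.
\item[(c)] The vector of suprema $(\sup_xu_i(t,x))_{i\leq d}$ belongs to $K$ for some $t\in I$ with positive probability if and only if the same is true of $(\sup_xv_i(t,x))_{i\leq d}$ and $\Phi(K)$.
\end{itemize}
\end{cor}

Theorem \ref{th:main} does not follow from a change of measure. For $d=1$ and $b=\bar b=0$, the process $h$ formally solves
\begin{align}\label{eq:formal}
\partial_th=\tfrac12\partial_x^2h+\tfrac12\Gamma(h)\big((\partial_xh)^2-\infty\big)+\dot W,\qquad\Gamma=\sigma'\circ\Phi^{-1},
\end{align}
and the laws of $h$ and $v$ can be mutually singular on every time interval (Remark \ref{rem:sing}). During a time $\tau$, the quadratic term moves the profile by a distance of order $\tau^{1/2}$ in $H$, so its Girsanov cost is of order one at every scale.

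We therefore keep this term. In Section \ref{sec:drift} we approximate its part at frequencies near $\tau^{-1/2}$ by the divergence, with respect to $\mu$, of a field of antisymmetric operators whose norm is at most a positive power of $\tau$. The resulting diffusion preserves $\mu$ exactly and changes energies very little. In Section \ref{sec:approx} we show that it stays within distance $\tau^{1/2+\kappa}$ of $h$ for a time $\tau$, for some $\kappa>0$. Errors of this size can be absorbed by a dimension-free Harnack inequality and summed over all scales. This is done in Section \ref{sec:pot}, and it shows that the hitting distributions of $h$, restricted to an event of high probability, have bounded energy.

Several ingredients have precedents. The local linearization of $\Phi(u)$ appears in \cite{FKM15}, and higher-order expansions of $u$ appear in \cite{HP15}. The antisymmetry of the Burgers drift with respect to a Gaussian measure is well known when $\Gamma$ is constant; see \cite{GP20}. Representing a divergence-free drift by an antisymmetric matrix is classical in finite dimensions \cite{Osa87}. Correcting an error during a later time interval is the idea of the time-shifted Girsanov method \cite{MS05,MRS22}, and using the hitting distribution as a test measure is the classical argument found, for instance, in \cite{BPP95}. For Gaussian descriptions of KPZ-type models at a fixed time or in the stationary state, see \cite{BG97,MRS22,GK26,TS26}. Results of that kind identify null sets, and do not say which null sets are visited.

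\section{Elements of Gaussian analysis}

We denote the norm and inner product of $H$ by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, the norm of $L^p(\X)$ by $|\cdot|_p$, the norm of $L^p(\mu)$ by $\|\cdot\|_p$, and the inner product of $L^2(\mu)$ by $(\cdot,\cdot)$. Let $(e_j)$ be the real trigonometric orthonormal basis of $H$ that diagonalizes $\Lambda$, and let $D_j$ be the derivative in the direction $e_j$. The transition semigroup $T_t=e^{t\cL}$ of $Z$ is symmetric in $L^2(\mu)$, and $(\cL F,G)=-\frac12\int\langle DF,DG\rangle\,d\mu$.

Constants $C$ may change from one occurrence to the next. So may the symbol $\nu(\tau)$, which denotes a positive quantity bounded by $C_q\tau^q$ for every $q>0$. We put $\tau_n=2^{-n}$ and $\nu_n=\nu(\tau_n)$.

For two families $f$ and $g$, define $\cT(f,g)=\sum_{s\leq t}(f_s,T_{t-s}g_t)$.

\begin{lemma}\label{lem:energy}
\begin{itemize}
\item[(a)] $\cT(f,g)\leq\cE(f)^{1/2}\cE(g)^{1/2}$ and $\cT(f,f)\geq\frac12\cE(f)$. The energies of the restrictions of $f$ to disjoint sets of times have sum at most $\cE(f)$.
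\item[(b)] If $\alpha_r=\sum_{s\leq r}T_{r-s}f_s$, then $\int_0^\infty\|D\alpha_r\|_2^2\,dr\leq\cE(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\EE[f_s(Z_s)g_t(Z_t)]=(f_s,T_{|t-s|}g_t)\geq0$. This and the Cauchy--Schwarz inequality give (a). The function $r\mapsto\|\alpha_r\|_2^2$ has derivative $-\|D\alpha_r\|_2^2$ between the times of $f$. Its jumps $\|f_s\|_2^2+2(f_s,\alpha_{s-})$ add up to $\cE(f)$. This gives (b).
\end{proof}

We shall use auxiliary equations of the form
\begin{align}\label{eq:Y}
dY_t=\big(-\tfrac12\Lambda Y_t+\beta(Y_t)\big)\,dt+dW_t .
\end{align}

\begin{lemma}\label{lem:stream}
Let $z\mapsto B(z)$ be a $C^1_b$ function of finitely many coordinates $\langle z,e_j\rangle$, whose values are antisymmetric matrices acting on these coordinates. Suppose that
\begin{align}\label{eq:div}
\beta(z):=B(z)\Lambda z-\sum_j(D_jB)(z)e_j
\end{align}
is bounded and Lipschitz. Then
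\begin{align}\label{eq:ibp}
(\langle\beta,DF\rangle,G)=\int\langle DF,B\,DG\rangle\,d\mu\qquad\text{for }F,G\in\mathbb D.
\end{align}
The transition semigroup $S_t$ of \eqref{eq:Y} preserves $\mu$. It is analytic on $L^2(\mu)$, with generator $\cL+\langle\beta,D\,\cdot\,\rangle$ on the domain of $\cL$, and
\begin{align}\label{eq:diss}
\int_0^\infty\|DS_tF\|_2^2\,dt\leq\|F\|_2^2 .
\end{align}
\end{lemma}

\begin{proof}
For smooth cylindrical $F$ and $G$, Gaussian integration by parts turns the left-hand side of \eqref{eq:ibp} into $\sum_{i,j}\int B_{ij}D_j(G\,D_iF)\,d\mu$. The second derivatives of $F$ cancel by antisymmetry, and \eqref{eq:ibp} follows by density.

Since $\beta$ is bounded, $\langle\beta,D\,\cdot\,\rangle$ is $\cL$-bounded with relative bound zero. The sum thus generates an analytic semigroup, characterized by the equation $F_t=T_tF+\int_0^tT_{t-r}\langle\beta,DF_r\rangle\,dr$. For cylindrical $F\in C_b^\infty$, the function $S_tF$ solves this equation, by the backward Kolmogorov equation of a finite-dimensional diffusion. Taking $G=1$ in \eqref{eq:ibp} shows that $\mu$ is invariant, so the two semigroups agree on $L^2(\mu)$. Taking $G=F$ gives $\frac d{dt}\|S_tF\|_2^2=-\|DS_tF\|_2^2$.
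\end{proof}

The next lemma uses the coupling by change of measure of \cite{ATW06}.

\begin{lemma}\label{lem:harnack}
Fix $\kappa>0$ and $C_0<\infty$, and let $\tau\leq1$. Let $U$ be the transition operator of \eqref{eq:Y} over an interval of length $\theta\in[\tau/4,2\tau]$, where $\beta$ may depend on time and has Lipschitz constant at most $C_0/\tau$. If $\|z-z'\|\leq\tau^{1/2+\kappa}$, then for every Borel $\psi\geq0$,
\begin{align}
U\psi(z')&\leq e^{C\tau^{2\kappa}}\big(U(\psi^{4/3})(z)\big)^{3/4},\label{eq:H1}\\
U\psi(z')&\leq e^{\tau^{\kappa/2}}U\psi(z)+\nu(\tau)\big(U(\psi^{5/4})(z)\big)^{4/5}.\label{eq:H2}
\end{align}
\end{lemma}

\begin{proof}
Let $Y_0=z$ and $\Delta_r=(1-r/\theta)e^{-r\Lambda/2}(z'-z)$. Then $Y+\Delta$ starts from $z'$, equals $Y$ at time $\theta$, and solves \eqref{eq:Y} with $dW_r$ replaced by $dW_r+k_r\,dr$, where
\[
k_r=-\theta^{-1}e^{-r\Lambda/2}(z'-z)+\beta(Y_r)-\beta(Y_r+\Delta_r),\qquad\int_0^\theta\|k_r\|^2dr\leq C\tau^{2\kappa}.
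\]
By Girsanov's theorem, $U\psi(z')=\EE[R\,\psi(Y_\theta)]$ with $R=\exp(-\int\langle k,dW\rangle-\frac12\int\|k\|^2dr)$. We have $\EE[R^p]^{1/p}\leq e^{Cp\tau^{2\kappa}}$ and $\PP\{\log R>\tau^{\kappa/2}\}\leq\exp(-\tau^{-\kappa}/C)$. H\"older's inequality gives \eqref{eq:H1}. Applied only on the event $\{\log R>\tau^{\kappa/2}\}$, it gives \eqref{eq:H2}.
\end{proof}

\section{Preliminaries}

For every compact box in $\cO$, there are regular coefficients that agree with the given ones on the box. We call the resulting equation a \emph{regularization}, and we choose its map $\Phi$ to agree with the original one on the box. The two solutions coincide until they leave the interior of the box.

For $z\in C(\X;\cO)$, let $\pi_t(z,K)=\PP_z\{t<\zeta,\ u_t\in K\}$. The following lemma is of the same nature as the results of \cite{PZ95}. We give a direct proof that allows for a finite lifetime.

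\begin{lemma}\label{lem:equiv}
The measures $\pi_t(z,\cdot)$, for $t>0$ and $z\in C(\X;\cO)$, are mutually equivalent.
\end{lemma}

\begin{proof}
Suppose that $\pi_t(z',K)>0$, and let $u'$ be the solution started from $z'$. Choose a compact box whose interior $\cO'$ contains the ranges of $z$ and $z'$, and such that with positive probability $u'$ stays in $\cO'$ up to time $t$ and $u'_t\in K$. Pass to a regularization on this box and write it as $\partial_ru=\frac12\partial_x^2u+\mathcal N(u)$, where $\mathcal N$ includes the noise term. For $0<\delta<t$, let $\ell(r)=1-r/\delta$ and let $\xi$ solve, on $[0,\delta]$,
\[
\partial_r\xi=\tfrac12\partial_x^2\xi+\ell^{-1}\big(\mathcal N(u'+\ell\xi)-\mathcal N(u')\big),\qquad\xi_0=z-z'.
\]
The coefficients of this equation vanish at $\xi=0$ and are Lipschitz in $\xi$, uniformly in $r$ and $\delta$. The usual moment and H\"older estimates show that $\xi$ is continuous and that $\sup_{r\leq\delta}|\xi_r-\xi_0|_\infty\to0$ in probability as $\delta\to0$.

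Let $\tilde u=u'+\ell\xi$ on $[0,\delta]$ and $\tilde u=u'$ afterwards. Since $\cO'$ is convex, for small $\delta$ there is positive probability that $\tilde u$ stays in $\cO'$ up to time $t$ and $\tilde u_t\in K$. The process $\tilde u$ solves the regularized equation from $z$ with the additional drift $-1_{\{r<\delta\}}\xi/\delta$, which is a.s.\ square integrable. By Girsanov's theorem and localization, its law is absolutely continuous with respect to the law of the solution from $z$. Hence $\pi_t(z,K)>0$.

This proves the equivalence for each fixed $t$. In particular, for all small $r$ the measures $\pi_r(z,\cdot)$ are nonzero for every $z$, and then the same holds for all $r$ by the Markov property. The identity $\pi_{r+t}=\pi_r\pi_t$ now shows that $\pi_{r+t}(z,\cdot)$ and $\pi_t(z,\cdot)$ are equivalent.
\end{proof}

\emph{From here to the end of Section \ref{sec:window}, the coefficients are regular, $h_0=Z_0$ has law $\mu$ and is independent of $W$, and $h$ and $Z$ are driven by the same noise.} We fix an integer time horizon $t_*$. For a random variable $X$, we write $X=O(\theta)$ if $\EE[|X|^p]^{1/p}\leq C_p\theta$ for every $p\geq1$, uniformly in the scale, in the space variables and in times up to $t_*$. We write $X=O_H(\theta)$ if $\|X\|=O(\theta)$. By Fubini's theorem, $X(x)=O(\theta)$ implies $|X|_p=O(\theta)$ for finite $p$.

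Let $P_t=e^{t\partial_x^2/2}$ be the heat semigroup on $\X$. The increments of the initial conditions are $O(|x-y|^{1/2})$ and the coefficients are bounded. The standard estimates \cite{Wal86} therefore give, for $X=u$, $h$ or $Z$,
\begin{align}\label{eq:holder}
X_t(x)=O(1),\qquad X_t(x)-X_s(y)=O(|t-s|^{1/4}+|x-y|^{1/2}).
\end{align}
Fix $a$ and $x$. If $\varphi$ is adapted and $\varphi_r(y)=O\big((|r-a|^{1/4}+|y-x|^{1/2})^k\big)$ for $r\geq a$, then the inequalities of Minkowski and Burkholder give
\begin{align}\label{eq:scaling}
P_{s-a}\varphi_a(x)=O\big((s-a)^{k/4}\big),\qquad\int_a^sP_{s-r}(\varphi_r\,dW_r)(x)=O\big((s-a)^{(k+1)/4}\big).
\end{align}

\section{A divergence-free approximation of the quadratic term}\label{sec:drift}

The construction is made for each component separately, so we describe it for $d=1$. For general $d$, the operator $B_n$ below is block diagonal. Let $\Psi=\Phi^{-1}$ and $\Gamma=\Psi''/\Psi'=\sigma'\circ\Psi$. Then $\Gamma\in C_b^2(\R)$. In the Neumann case, we identify functions on $\X$ with even functions on the circle.

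Given $n$ and a small $\varepsilon>0$, put
\[
\tau=\tau_n,\qquad\lambda=\tau^{-1/2},\qquad\lambda_\pm=\lambda^{1\pm\varepsilon}.
\]
The symbol $\lambda^{\theta+}$ stands for $C\lambda^{\theta+c\varepsilon}$, where $c\geq1$ is an absolute constant. It is used finitely many times, and we fix $\varepsilon$ so that $c\varepsilon\leq1/20$ each time. We set $\kappa=\varepsilon/10$.

Let $\bar\Pi$ and $\Pi$ be the Fourier projections on $\{|k|\leq\lambda_+\}$ and on $\{\lambda_-<|k|\leq\lambda_+\}$. By the theorem of M.~Riesz, they are bounded on $L^4$ uniformly in $n$. The operator $\mathcal R=\partial_x^{-1}\Pi$ is antisymmetric on $L^2$ of the circle and has norm at most $1/\lambda_-$. For $z\in H$, define
\[
\bar\eta=\partial_x\bar\Pi z,\qquad\eta=\partial_x\Pi z,\qquad\gamma=\Gamma(\bar\Pi z),\qquad\dot\gamma=\Gamma'(\bar\Pi z),\qquad\chi=\chi_0\big(\lambda^{-2-4\varepsilon}|\bar\eta|_4^4\big),
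\]
where $\chi_0$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$. Set
\begin{align}\label{eq:B}
B^0(z)q=-\tfrac13\big[\Pi(\gamma\eta\,\mathcal Rq)+\mathcal R(\gamma\eta\,\Pi q)\big],\qquad B_n=\chi B^0 .
\end{align}
These operators are antisymmetric, and they preserve even functions when $z$ is even. Let $\beta_n$ be obtained from $B_n$ by \eqref{eq:div}.

\begin{prop}\label{prop:drift}
\begin{itemize}
\item[(a)] Lemma \ref{lem:stream} applies to $B_n$, and
\[
\sup_z\|B_n(z)\|_{\rm op}\leq\lambda^{-1/4+},\qquad\sup_z\|\beta_n(z)\|\leq\lambda^{1+},\qquad\mathrm{Lip}(\beta_n)\leq\lambda^{7/4+}.
\]
\item[(b)] If $|\bar\eta|_4\leq\lambda^{1/2+\varepsilon}$, then $\|\beta_n(z)-\frac12\Pi(\gamma\eta^2)\|\leq\lambda^{3/4+}$.
\end{itemize}
\end{prop}

\begin{proof}
On the support of $\chi$, Bernstein's inequalities give
\begin{align}\label{eq:factors}
|\gamma|_\infty+|\dot\gamma|_\infty\leq C,\qquad|\eta|_4+|\bar\eta|_4\leq\lambda^{1/2+},\qquad|\eta|_\infty+|\bar\eta|_\infty\leq\lambda^{3/4+}.
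\end{align}
For $\|q\|\leq1$ they also give $|\bar\Pi q|_\infty\leq\lambda^{1/2+}$, $|\partial_x\bar\Pi q|_4\leq\lambda^{5/4+}$ and $|\partial_x\bar\Pi q|_\infty\leq\lambda^{3/2+}$. Thus differentiation with respect to $z$ in a unit direction multiplies each bound in \eqref{eq:factors} by at most $\lambda^{3/4+}$. Likewise, $\|D\chi\|\leq\lambda^{3/4+}$ and $\|D^2\chi\|_{\rm op}\leq\lambda^{3/2+}$. From \eqref{eq:B} we get $\|B^0\|_{\rm op}\leq\lambda^{-1/4+}$ on the support of $\chi$.

We have
\begin{align}\label{eq:beta}
\beta_n=\chi\Big(B^0\Lambda z-\sum_j(D_jB^0)e_j\Big)-B^0D\chi,
\end{align}
and the last term has norm at most $\lambda^{1/2+}$. Since $\mathcal R\partial_x^2z=\eta$ and $2\gamma\eta\,\partial_x\eta=\partial_x(\gamma\eta^2)-\dot\gamma\bar\eta\eta^2$,
\begin{align}\label{eq:main}
B^0\Lambda z=\tfrac12\Pi(\gamma\eta^2)-\tfrac16\mathcal R(\dot\gamma\bar\eta\eta^2)+B^0\mathcal R\eta .
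\end{align}
By \eqref{eq:factors}, the first term has norm at most $\lambda^{1+}$ and the other two have norm at most $\lambda^{3/4+}$.

In the sum in \eqref{eq:beta}, only the $e_j$ in the range of $\Pi$ contribute. Summing over these, we find
\begin{align}\label{eq:trace}
-3\sum_j(D_jB^0)e_j=\Pi(\gamma s_1+\dot\gamma\eta s_2)+\mathcal R(\gamma s_3+\dot\gamma\eta s_4),
\end{align}
where $s_1=\sum e_j'\,\mathcal Re_j$, $s_2=\sum e_j\,\mathcal Re_j$, $s_3=\sum e_j'e_j$ and $s_4=\sum e_j^2$. Clearly $|s_2|_\infty\leq\lambda^{0+}$ and $|s_4|_\infty\leq\lambda^{1+}$. On the circle, $s_1$ is constant and $s_3=0$. In the Neumann case, $s_1=\pi^{-1}\sum_k(\cos2kx-1)$ and $s_3=-\pi^{-1}\sum_kk\sin2kx$, with $\lambda_-<k\leq\lambda_+$. In both cases $|s_3|_2\leq\lambda^{3/2+}$, and there is a constant $c_1$ with $|c_1|\leq\lambda^{1+}$ and $|s_1-c_1|_2\leq\lambda^{1/2+}$. Finally, $c_1\Pi\gamma=c_1\mathcal R(\dot\gamma\bar\eta)$. Hence \eqref{eq:trace} has norm at most $\lambda^{1/2+}$.

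This proves (b) and the first two bounds in (a). Every term above was estimated through the bounds \eqref{eq:factors} on its factors and the bounds on $\chi$ and $D\chi$. By the product rule, the derivative of $\beta_n$ in a unit direction is at most $\lambda^{1+}\lambda^{3/4+}$, and $B_n$ has a bounded derivative.
\end{proof}

\section{Approximation of the solution over short intervals}\label{sec:approx}

For $a\in\tau_n\mathbb N_0$, let $Y^{n,a}$ be the solution on $[a,a+\tau_n]$ of \eqref{eq:Y} with $\beta=\beta_n$ and $Y^{n,a}_a=h_a$, driven by the same noise as $h$. The purpose of this section is to prove the following estimate.

\begin{prop}\label{prop:approx}
We have $\displaystyle\sup_{s\in[a,a+\tau_n]}\|h_s-Y^{n,a}_s\|=O(\tau_n^{1/2+2\kappa})$.
\end{prop}

We fix one component and omit its index. For $a<s$ and an adapted field $\varphi$, put
\[
Q[\varphi]=P_{s-a}(\varphi_a^2)+2\int_a^sP_{s-r}(\varphi_r\,dW_r)-\varphi_s^2,\qquad Q=Q[Z],\qquad\rho=h-Z .
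\]

\begin{lemma}\label{lem:taylor}
We have $\rho_s(x)-\rho_s(y)=O(|x-y|^{2/3})$, $Q=O((s-a)^{1/2})$, and
\begin{align}\label{eq:expansion}
h_s=P_{s-a}h_a+\int_a^sP_{s-r}\,dW_r+\tfrac12\Gamma(h_a)\,Q+O\big((s-a)^{7/12}\big).
\end{align}
\end{lemma}

\begin{proof}
Fix $x$, and put $\theta=s-a$, $\bar h=h-h_a(x)$ and $\bar Z=Z-Z_a(x)$. In the mild form of \eqref{eq:spde} on $[a,s]$, the term containing $b$ is $O(\theta)$. The term containing $\bar b$ is $O(\theta^{3/4})$, because $\partial_xP_{s-r}\bar b(u_r)=O((s-r)^{-1/4})$ by \eqref{eq:holder}. Therefore,
\[
\Psi(h_s)=P_{s-a}\Psi(h_a)+\int_a^sP_{s-r}(\Psi'(h_r)\,dW_r)+O(\theta^{3/4}).
\]
Expand $\Psi$ to second order and $\Psi'$ to first order around $h_a(x)$, bound the remainders by \eqref{eq:holder} and \eqref{eq:scaling}, and divide by $\Psi'(h_a(x))$. At the point $x$, this gives
\begin{align}\label{eq:exp0}
h_s=P_{s-a}h_a+\int_a^sP_{s-r}\,dW_r+\tfrac12\Gamma(h_a)\,Q[\bar h]+O(\theta^{3/4}),\qquad Q[\bar h]=O(\theta^{1/2}).
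\end{align}
By \eqref{eq:Z}, we also have
\begin{align}\label{eq:expZ}
Z_s=P_{s-a}Z_a+\int_a^sP_{s-r}\,dW_r+O(\theta).
\end{align}
Hence $\rho_s=P_\theta\rho_{s-\theta}+O(\theta^{1/2})$ for $0<\theta\leq s$. Take $\theta=s\wedge|x-y|^{4/3}$. Since $\rho_0=0$ and $\partial_xP_\theta\rho_{s-\theta}=O(\theta^{-1/4})$, we obtain $\rho_s(x)-\rho_s(y)=O(|x-y|^{2/3})$. The same relation then gives $\rho_r-\rho_a=O((r-a)^{1/3})$.

Consequently, $\bar h_r(y)-\bar Z_r(y)=O\big((|r-a|^{1/4}+|y-x|^{1/2})^{4/3}\big)$. By \eqref{eq:scaling}, $Q[\bar h]-Q[\bar Z]=O((s-a)^{7/12})$ at $x$. Finally, $Q[\bar Z]-Q[Z]=O(s-a)$ by \eqref{eq:expZ}. Substitution in \eqref{eq:exp0} completes the proof.
\end{proof}

Now let $s-a\leq\tau=\tau_n$. Write $\partial_xZ_r=\sum_k\xi_r(k)e^{ikx}$ and ${:}X{:}=X-\EE[X]$. For $\Sigma\subset\mathbb Z^2$, define
\[
Q^\Sigma=\sum_{(k,l)\in\Sigma}e^{i(k+l)x}\int_a^se^{-(k+l)^2(s-r)/2}\,{:}\xi_r(k)\xi_r(l){:}\,dr .
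\]
Let $\Sigma_1$ be the set of pairs with $|k|,|l|\in\,]\lambda_-,\lambda_+]$, and let $\Sigma_2$ be the subset on which, in addition, $|k+l|\in\,]2\lambda_-,\lambda_+/2]$. Note that
\begin{align}\label{eq:Q1}
Q^{\Sigma_1}=\int_a^sP_{s-r}\,{:}(\partial_x\Pi Z_r)^2{:}\,dr .
\end{align}

\begin{lemma}\label{lem:wick}
For $j=1,2$, we have $Q-Q^{\Sigma_j}=O_H(\lambda^{-1-\varepsilon/2})$.
\end{lemma}

\begin{proof}
The Gaussian processes $\xi(k)$ and $\xi(k')$ are independent unless $|k|=|k'|$, and then their covariance at times $r,r'$ is at most $Ce^{-k^2|r-r'|/2}$ in modulus. By Wick's formula, each term of $Q^\Sigma$ is correlated with at most eight terms, and
\[
\EE\big[\|Q^\Sigma\|^2\big]\leq C\sum_{(k,l)\in\Sigma}\omega(k+l)\,\big(\omega(k)\wedge\omega(l)\big),\qquad\omega(k)=\tau\wedge k^{-2}.
\]
The sum of $\omega(k)$ over all $k$ is at most $C\lambda^{-1}$, and its sum over $|k|\notin\,]2\lambda_-,\lambda_+/2]$ is at most $C\lambda^{-1-\varepsilon}$. So the series converge, and $\EE[\|Q^\Sigma\|^2]\leq C\lambda^{-2-\varepsilon}$ when $\Sigma\cap\Sigma_2=\emptyset$. All moments are equivalent on the second chaos, so $Q^{\mathbb Z^2}-Q^{\Sigma_j}=O_H(\lambda^{-1-\varepsilon/2})$.

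It remains to compare $Q$ with $Q^{\mathbb Z^2}$. Let $Z^M$ and $W^M$ be the projections of $Z$ and $W$ on the frequencies $|k|\leq M$, and define $Q^M$ like $Q$, using $Z^M$ and $W^M$. By the It\^o isometry and dominated convergence, $Q^M\to Q$ in $L^2(\Omega;H)$. It\^o's formula for $(Z^M)^2$ gives
\[
Q^M=\int_a^sP_{s-r}\big[{:}(\partial_xZ^M_r)^2{:}+(Z_r^M)^2+d_M\big]\,dr,\qquad d_M=\EE[(\partial_xZ_0^M)^2]-\sum e_j^2,
\]
where the last sum runs over frequencies at most $M$. On the circle, $d_M$ is a constant that is bounded in $M$. In the Neumann case, it differs from $-\frac2\pi\sum_{k=1}^M\cos2kx$ by a uniformly bounded function. In both cases $\|P_rd_M\|\leq Cr^{-1/4}$ for $r\leq1$. Since $(Z^M_r)^2=O(1)$, we conclude that $Q-Q^{\mathbb Z^2}=O_H(\tau^{3/4})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Write $Y=Y^{n,a}$, and let $V_r=Z_r+e^{-(r-a)\Lambda/2}\rho_a$. This is the solution of \eqref{eq:Y} with $\beta=0$ and $V_a=h_a$. By Proposition \ref{prop:drift}(a),
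\begin{align}\label{eq:YV}
\|Y_r-V_r\|\leq\lambda^{-1+},\qquad\|\beta_n(Y_r)-\beta_n(V_r)\|\leq\lambda^{3/4+}.
\end{align}
With $\theta=\lambda_+^{-2}$, Lemma \ref{lem:taylor} gives $\rho_a-P_\theta\rho_a=O(\lambda_+^{-2/3})$ and $\partial_xP_\theta\rho_a=O(\lambda_+^{1/3})$. By Bernstein's inequality,
\begin{align}\label{eq:VZ}
|\partial_x\bar\Pi(V_r-Z_r)|_4=O(\lambda_+^{1/3}).
\end{align}
The Gaussian fields $\partial_x\bar\Pi Z_r$ and $\partial_x\Pi Z_r$ are $O(\lambda_+^{1/2})$. So $V_r$ satisfies the condition of Proposition \ref{prop:drift}(b) outside an event of probability at most $\nu_n$. Using \eqref{eq:YV} and \eqref{eq:VZ}, we obtain
\[
\beta_n(Y_r)=\tfrac12\Pi\big(\Gamma(\bar\Pi V_r)(\partial_x\Pi Z_r)^2\big)+O_H(\lambda^{5/6+}).
\]

Let $\tilde\gamma$ be the Fej\'er mean of $\Gamma(h_a)$ of degree $\lfloor\lambda_-\rfloor$. It is bounded, $\Pi\tilde\gamma=0$, and \eqref{eq:holder} gives
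\[
\tilde\gamma-\Gamma(h_a)=O(\lambda^{-1/2+}),\qquad\tilde\gamma(x)-\tilde\gamma(y)=O(|x-y|^{1/2}).
\]
Comparing $h_a$ with its own Fej\'er mean, and using $V_r-h_a=O(\lambda^{-1/2})$, we also get $|\bar\Pi V_r-h_a|_4=O(\lambda^{-1/2+})$. We may therefore replace $\Gamma(\bar\Pi V_r)$ by $\tilde\gamma$, with error $O_H(\lambda^{1/2+})$. Next, $\EE[(\partial_x\Pi Z_r)^2]$ is the sum of a constant and a function of $L^2$ norm at most $\lambda^{1/2+}$. Since $\Pi\tilde\gamma=0$,
\[
\beta_n(Y_r)=\tfrac12\Pi(\tilde\gamma X_r)+O_H(\lambda^{5/6+}),\qquad X_r={:}(\partial_x\Pi Z_r)^2{:}=O(\lambda^{1+}).
\]
Moreover, $P_{s-r}(\tilde\gamma X_r)-\tilde\gamma P_{s-r}X_r=O(\lambda^{1/2+})$. Integrating in $r$ and using \eqref{eq:Q1} yields
\[
\int_a^sP_{s-r}\beta_n(Y_r)\,dr=\tfrac12\Pi(\tilde\gamma Q^{\Sigma_1})+O_H(\lambda^{-7/6+}).
\]
The Fourier supports are such that $\Pi(\tilde\gamma Q^{\Sigma_2})=\tilde\gamma Q^{\Sigma_2}$. By Lemma \ref{lem:wick} and the bound $Q=O(\lambda^{-1})$, the last display equals $\frac12\Gamma(h_a)Q+O_H(\lambda^{-1-\varepsilon/2})$. On the other hand,
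\[
Y_s=P_{s-a}h_a+\int_a^sP_{s-r}\,dW_r+\int_a^sP_{s-r}\beta_n(Y_r)\,dr+O_H(\tau).
\]
Comparison with \eqref{eq:expansion} shows that $h_s-Y_s=O_H(\tau^{1/2+\varepsilon/4})$ for each $s$.

To take the supremum, observe that the time increments of $h$, $V$ and $Y-V$ are $O_H(|s-s'|^{1/4})$, uniformly in $n$. For $Y-V$, this follows from $\tau^{3/4}\sup\|\beta_n\|\leq C$. By Kolmogorov's criterion, the $\frac18$-H\"older seminorm of $s\mapsto h_s-Y_s\in H$ is $O(1)$. Using a grid of mesh $\tau^8$, we see that the supremum has $L^p(\Omega)$ norm at most $C_p(\tau^{1/2+\varepsilon/4-7/p}+\tau)$. As $p$ is arbitrarily large and $2\kappa<\varepsilon/4$, the proof is complete.
\end{proof}

\begin{remark}\label{rem:sing}
The quadratic term can be detected from the path. Take $d=1$ on the circle, with $\sigma'>0$, and let $0<t_1<t_2$. Put $q(z)=\tau\big((\partial_x\Pi P_\tau z)^2-\EE[(\partial_x\Pi P_\tau Z_0)^2]\big)$ and
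\[
\mathcal S_n(h)=\sum_a\langle h_{a+\tau}-P_\tau h_a,\,q(h_a)\rangle,
\]
where $a$ runs over the multiples of $\tau$ in $[t_1,t_2-\tau]$. We have $q(Z_a)=O(\lambda^{-1})$ and, by \eqref{eq:VZ}, $q(h_a)-q(Z_a)=O_H(\lambda^{-7/6+})$. The noise term of \eqref{eq:expansion} contributes a martingale of variance at most $C\tau$. By Lemmas \ref{lem:taylor} and \ref{lem:wick} with $s=a+\tau$, up to terms that vanish in probability,
\[
\mathcal S_n(h)=\frac\tau2\sum_a\int\Gamma(h_a(x))\,\vartheta_a(x)\,dx,\qquad\vartheta_a=\tau^{-1}Q^{\Sigma_1}q(Z_a)=O(1).
\]
Wick's formula expresses $c_n=\EE[\vartheta_a(x)]$ as a sum of positive terms, and those with $|k|,|l|\in[\lambda,2\lambda]$ show that $\liminf c_n>0$. The variables $\vartheta_a$ depend only on $\Pi Z$, whose spectral gap is at least $\lambda_-^2/2$. Their averages over any fixed time interval therefore differ from $c_n$ by a quantity that tends to $0$ in $L^2(\Omega)$. By \eqref{eq:holder}, $\mathcal S_n(h)-\frac12c_n\int_{t_1}^{t_2}\!\int\Gamma(h)\,dx\,dt\to0$ in probability, whereas $\mathcal S_n(Z)\to0$. Since $\Gamma>0$, the law of $h$ on $[t_1,t_2]$ is singular with respect to that of $Z$, which is equivalent to that of $v$.
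\end{remark}

\section{Comparison of potentials}\label{sec:pot}

In this section, $N$ is an integer larger than a constant that depends only on the equation. Define
\[
\Xi_s=\Xi^N_s=\sup\big\{\tau_n^{-1/2-\kappa}\|h_r-Y_r^{n,a}\|:\ n\geq N,\ a\in\tau_n\mathbb N_0,\ r\in[a,a+\tau_n],\ r\leq s\big\}.
\]
By Proposition \ref{prop:approx}, the supremum over level $n$ alone, up to time $t_*$, is $O(\tau_n^{\kappa/2})$. Hence $\Xi$ is adapted, nondecreasing and a.s.\ continuous, with $\Xi_0=0$, and
\begin{align}\label{eq:Xi}
\PP\{\Xi^N_{t_*}>1/2\}\leq\nu_N .
\end{align}

For a target time $t\in\,]0,\tau_N]$, set
\[
a_n(t)=\max\big\{0,\ \tau_n(\lceil t/\tau_n\rceil-2)\big\},\qquad n\geq N.
\]
Then $a_N(t)=0$ and $a_n(t)\uparrow t$. If $a_{n+1}(t)>0$, then $a_{n+1}(t)-a_n(t)$ equals $\tau_n$ or $\tau_n/2$. For $0\leq s\leq r\leq t$, let $U^t_{s,r}$ be the transition operator of \eqref{eq:Y} with drift $\beta_n$ on $[a_n(t),a_{n+1}(t)[$. Since $\sum_n\tau_n\sup\|\beta_n\|<\infty$, the solution extends continuously to time $t$. For $F$ bounded and continuous on $H$,
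\begin{align}\label{eq:limit}
U^t_{a_n(t),r_n}F(z_n)\to F(z)\qquad\text{if }z_n\to z\text{ and }a_n(t)\leq r_n\leq t.
\end{align}
By Lemma \ref{lem:stream}, all the operators $U^t_{s,r}$ preserve $\mu$. They are thus contractions of $L^p(\mu)$, and $U^t_{a_n(t),t}$ tends strongly to the identity on $L^2(\mu)$.

Let $f$ and $g$ be families with times in $[0,\tau_N]$ and $]0,\tau_N]$ respectively. Define
\[
\phi_s^t=U^t_{s,t}g_t,\qquad\cU(f,g)=\sum_{s\leq t}(f_s,\phi^t_s).
\]
Let $\cD_n$ be the collection of intervals $]k\tau_n,(k+1)\tau_n]$ contained in $]0,\tau_N]$. If $J\in\cD_n$, then the times $a_m(t)$, $m\leq n$, and the operators $U^t_{s,r}$, $r\leq a_n(t)$, are the same for all $t\in J$. We denote them by $a_m(J)$ and $U^J_{s,r}$, and we put
\[
\psi_J=\sum_{t\in J}\phi^t_{a_n(J)},\qquad\phi^J_s=\sum_{t\in J}\phi^t_s=U^J_{s,a_n(J)}\psi_J\quad\text{for }s\leq a_n(J).
\]

\subsection{Comparison with the Gaussian process}

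\begin{lemma}\label{lem:sector}
\begin{itemize}
\item[(a)] For all $n\geq N$, $\sum_{J\in\cD_n}\|\psi_J\|_2^2\leq4\,\cE(g)$.
\item[(b)] $|\cU(f,g)-\cT(f,g)|\leq\frac14\,\cE(f)^{1/2}\cE(g)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $r>s$ in $]a_n(t),a_{n+1}(t)[$, Lemma \ref{lem:stream} gives
\[
\frac d{dr}(T_{r-s}f_s,\phi^t_r)=-\int\langle D\phi^t_r,B_nDT_{r-s}f_s\rangle\,d\mu .
\]
Integrate from $s$ to $s\vee a_m(t)$, sum over $s<t$, and let $m\to\infty$. With $\alpha$ as in Lemma \ref{lem:energy},
\[
\cU(f,g)-\cT(f,g)=\sum_{n\geq N}\sum_{J\in\cD_{n+1}}\int_{a_n(J)}^{a_{n+1}(J)}\int\langle D\phi^J_r,B_nD\alpha_r\rangle\,d\mu\,dr .
\]
For given $n$, almost every $r$ belongs to at most two of the intervals of integration. By \eqref{eq:diss}, the integral of $\|D\phi_r^J\|_2^2$ over the interval attached to $J$ is at most $\|\psi_J\|_2^2$. Put $\delta_n=\sqrt2\sup_z\|B_n(z)\|_{\rm op}$ and $A_n(g)=(\sum_{J\in\cD_n}\|\psi_J\|_2^2)^{1/2}$. The Cauchy--Schwarz inequality and Lemma \ref{lem:energy}(b) give
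\begin{align}\label{eq:sector}
|\cU(f,g)-\cT(f,g)|\leq\cE(f)^{1/2}\sum_{n\geq N}\delta_nA_{n+1}(g).
\end{align}
By Proposition \ref{prop:drift}(a), we may assume that $\sum_{n\geq N}\delta_n\leq1/8$.

Fix $J\in\cD_m$ with $\|\psi_J\|_2>0$. Apply this argument to the restriction $g|_J$ and to the family that consists of $\psi_J/\|\psi_J\|_2$ at time $a_m(J)$. Since $\alpha_r=0$ for $r<a_m(J)$, only the levels $n\geq m$ contribute. By Lemma \ref{lem:energy}(a),
\[
\|\psi_J\|_2\leq\cE(g|_J)^{1/2}+\sum_{n\geq m}\delta_nA_{n+1}(g|_J).
\]
Taking $\ell^2$ norms over $J\in\cD_m$ gives $A_m(g)\leq\cE(g)^{1/2}+\frac18\sup_nA_n(g)$. The supremum is finite, being at most $\sum_t\|g_t\|_2$. This proves (a), and (b) follows from \eqref{eq:sector}.
\end{proof}

\subsection{Comparison with the nonlinear process}

For $s\leq t$, let $w^t_s$ be the indicator of the event that
\[
\|h_r-Y_r^{n,a_n(t)}\|\leq\tau_n^{1/2+\kappa}\qquad\text{for all }n\geq N\text{ and all }r\in[a_n(t),a_{n+1}(t)]\cap[0,s].
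\]
It is adapted and nonincreasing in $s$, and it equals $1$ on $\{\Xi_s\leq1\}$. Moreover, $w^t_{a_n(t)}\downarrow w^t_t$.

\begin{lemma}\label{lem:density}
Let $t\in\,]0,\tau_N]$ and $a_n=a_n(t)$. For every Borel $\psi\geq0$ and every $n\geq N$,
\[
m_n(\psi):=\EE\big[w^t_{a_n}\,U^t_{a_n,a_{n+1}}\psi(h_{a_n})\big]\leq2\|\psi\|_{4/3}\qquad\text{and}\qquad\EE\big[w^t_t\,\psi(h_t)\big]\leq2\|\psi\|_{4/3}.
\]
\end{lemma}

\begin{proof}
If $a_n=0$, then $m_n(\psi)=\int\psi\,d\mu$. If $a_{n+1}>0$, let $\tilde\psi=(U^t_{a_{n+1},a_{n+2}}(\psi^{4/3}))^{3/4}$. By \eqref{eq:H1} and the Markov property of $Y^{n,a_n}$,
\[
m_{n+1}(\psi)\leq e^{C\tau_n^{2\kappa}}\EE\big[w^t_{a_n}\tilde\psi(Y^{n,a_n}_{a_{n+1}})\big]=e^{C\tau_n^{2\kappa}}m_n(\tilde\psi).
\]
Since $\mu$ is invariant, $\|\tilde\psi\|_{4/3}=\|\psi\|_{4/3}$. The first bound follows by induction, because $\prod_{n\geq N}e^{C\tau_n^{2\kappa}}\leq2$ for large $N$. By \eqref{eq:limit}, the second bound holds for $\psi$ bounded and continuous on $H$, and hence for all Borel $\psi\geq0$.
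\end{proof}

We call a stopping time $S$ \emph{admissible} if it takes finitely many values, all in $[0,\tau_N]\cup\{\infty\}$, and $\Xi_S\leq1$ on $\{S<\infty\}$. By Lemma \ref{lem:density}, there are then functions $f^S_s\in L^4(\mu)$ such that
\[
\PP\{S=s,\ h_s\in dz\}=f^S_s(z)\,\mu(dz).
\]
They form a family $f^S$ of mass $\PP\{S<\infty\}$. For a family $g$ as above, put
\[
L_s=\sum_{t\geq s}w^t_t\,g_t(h_t),\qquad L_\infty=0 .
\]

\begin{prop}\label{prop:compare}
For every admissible $S$, and with $\nu_N$ independent of $S$ and $g$,
\[
\cU(f^S,g)\leq2\,\EE[L_S]+\nu_N\cE(g)^{1/2},\qquad\EE[L_S]\leq2\,\cU(f^S,g)+\nu_N\cE(g)^{1/2}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:density}, all the terms are continuous in $g_t\in L^2(\mu)$. We may therefore assume that each $g_t$ is bounded and continuous on $H$. Define
\[
I_n=\EE\Big[\sum_{t\geq S}w^t_{S\vee a_n(t)}\,\phi^t_{S\vee a_n(t)}(h_{S\vee a_n(t)})\Big].
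\]
Since $S$ is admissible, $I_N=\cU(f^S,g)$. By \eqref{eq:limit}, $I_n\to\EE[L_S]$.

We compare $I_n$ with $I_{n+1}$. The terms with $a_{n+1}(t)\leq S$ are the same in both. We group the other terms according to the interval $J\in\cD_{n+2}$ that contains $t$. Fix $J$, and write $a$, $a'$, $a''$ for $a_n(J)$, $a_{n+1}(J)$, $a_{n+2}(J)$. We may assume that $a'>0$. Let $Y=Y^{n,a}$, let $r=S\vee a$, and for $s\leq a'$ let $w_s$ be the common value of $w^t_s$, $t\in J$. Set
\[
M_J=w_a\max_s\Big(U^J_{s,a''}(\psi_J^{5/4})(Y_s)\Big)^{4/5},
\]
where $s$ runs over $a$, $a'$ and the values of $S$ between them. The expression in the large parentheses is a bounded martingale in $s\in[a,a']$. By Doob's inequality in $L^{6/5}$, Jensen's inequality and Lemma \ref{lem:density},
\begin{align}\label{eq:M}
\EE\big[M_J^{3/2}\big]\leq C\,m_n\big(U^J_{a',a''}(\psi_J^{3/2})\big)\leq C\|\psi_J\|_2^{3/2}.
\end{align}

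Write $X\approx X'$ if each of the two numbers is at most $\exp(\tau_n^{\kappa/2})$ times the other plus $\nu_n\|\psi_J\|_2$. We claim that
\begin{align*}
\EE\big[1_{\{S<a'\}}w_r\,\phi^J_r(h_r)\big]&\approx\EE\big[1_{\{S<a'\}}w_r\,\phi^J_r(Y_r)\big]=\EE\big[1_{\{S<a'\}}w_r\,\phi^J_{a'}(Y_{a'})\big]\\
&\approx\EE\big[1_{\{S<a'\}}w_{a'}\,\phi^J_{a'}(Y_{a'})\big]\approx\EE\big[1_{\{S<a'\}}w_{a'}\,\phi^J_{a'}(h_{a'})\big].
\end{align*}
Indeed, for $s\in[a,a']$ we have $a''-s\in[\tau_n/4,2\tau_n]$, and $\|h_s-Y_s\|\leq\tau_n^{1/2+\kappa}$ when $w_s=1$. The first and last relations thus follow from \eqref{eq:H2} and \eqref{eq:M}. To bound $\phi^J_s(Y_s)$ in terms of $\phi_s^J(h_s)$ with the remainder still evaluated at $Y_s$, we use the coupling of Lemma \ref{lem:harnack} with $z=Y_s$ and $z'=h_s$: since also $\PP\{\log R<-\tau^{\kappa/2}\}\leq\nu(\tau)$, it gives
\[
U\psi(z)=\EE[\psi(Y_\theta)]\leq e^{\tau^{\kappa/2}}U\psi(z')+\nu(\tau)\big(U(\psi^{5/4})(z)\big)^{4/5}.
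\]
The equality in the claim is optional stopping for the martingale $\phi^J_s(Y_s)$. For the remaining relation, note that $w_a\phi^J_{a'}(Y_{a'})\leq M_J$ and that $\PP\{w_a\neq w_{a'}\}\leq\nu_n$ by Proposition \ref{prop:approx}. It then follows from H\"older's inequality and \eqref{eq:M}.

The two ends of the chain are the contributions of $J$ to $I_n$ and to $I_{n+1}$. By Lemma \ref{lem:sector}(a), $\sum_{J\in\cD_{n+2}}\|\psi_J\|_2\leq4\tau_n^{-1/2}\cE(g)^{1/2}$. Hence each of $I_n$ and $I_{n+1}$ is at most $\exp(3\tau_n^{\kappa/2})$ times the other plus $\nu_n\cE(g)^{1/2}$. For large $N$, the product of these factors over $n\geq N$ is at most $2$, and iteration gives the result.
\end{proof}

The stopping time $S=0$ is admissible, and $\cU(f^0,g)$ is the mass $|g|$ of $g$. In this case, Proposition \ref{prop:compare} reads
\begin{align}\label{eq:first}
\tfrac12|g|-\nu_N\cE(g)^{1/2}\leq\EE[L_0]\leq2|g|+\nu_N\cE(g)^{1/2}.
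\end{align}

\section{Hitting probabilities and polar sets}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:quant}}\label{sec:window}

In this subsection, the constants $C$ are absolute.

\begin{lemma}\label{lem:hit}
If $S$ is admissible and $S>0$, then $\cE(f^S)\leq32\,\PP\{S<\infty\}+\nu_N$.
\end{lemma}

\begin{proof}
Take $g=f^S$. By Lemmas \ref{lem:energy}(a) and \ref{lem:sector}(b), $\cU(g,g)\geq\frac14\cE(g)$. Since $L_S\leq L_0$, Proposition \ref{prop:compare} and \eqref{eq:first} give
\[
\tfrac14\cE(g)\leq4\,\PP\{S<\infty\}+\nu_N\cE(g)^{1/2}.
\]
As $\cE(g)<\infty$, the conclusion follows from Young's inequality.
\end{proof}

\begin{prop}\label{prop:window}
Let $G$ be relatively open in $]0,\tau_N]\times\cC$. Put $p=\PP\{h\text{ hits }G\}$ and $p'=\PP\{h\text{ hits }G,\ \Xi_{\tau_N}\leq1\}$. Then
\[
\text{\rm(a)}\quad\frac{(p')^2}{p'+\nu_N}\leq C\,\mathrm C(G),\qquad\qquad\text{\rm(b)}\quad\mathrm C(G)\leq Cp+\nu_N .
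\]
\end{prop}

\begin{proof}
Let $\Theta$ be a finite subset of $]0,\tau_N]$. For (a), let $S$ be the first $s\in\Theta$ such that $(s,h_s)\in G$ and $\Xi_s\leq1$. Then $S$ is admissible and $f^S$ can be taken to be carried by $G$. By the definition of $\mathrm C(G)$ and Lemma \ref{lem:hit},
\[
\PP\{S<\infty\}^2\leq\mathrm C(G)\,\cE(f^S)\leq\mathrm C(G)\big(32\,\PP\{S<\infty\}+\nu_N\big).
\]
When $\Theta$ increases to a dense set, $\PP\{S<\infty\}$ increases to a limit that is at least $p'$, because $h$ is continuous in $\cC$. This proves (a).

For (b), let $g$ have mass $1$ and be carried by $G$, and let $\Theta$ contain the times of $g$. Let $S'$ be the first $s\in\Theta$ such that $(s,h_s)\in G$ or $\Xi_s>1/2$. Set $S=S'$ if $S'<\infty$ and $\Xi_{S'}\leq1$, and $S=\infty$ otherwise. Then $S$ is admissible, and $\PP\{S<\infty\}\leq p+\nu_N$ by \eqref{eq:Xi}. By Proposition \ref{prop:compare} and Lemmas \ref{lem:energy}(a), \ref{lem:sector}(b) and \ref{lem:hit},
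\[
\EE[L_S]\leq\big(\tfrac52\cE(f^S)^{1/2}+\nu_N\big)\cE(g)^{1/2}\leq(Cp^{1/2}+\nu_N)\,\cE(g)^{1/2}.
\]
Since $g$ is carried by $G$, we have $L_0=L_{S'}$. Since $\Xi$ is continuous, $\PP\{S\neq S'\}\to0$ as $\Theta$ increases to a dense set. The variable $L_0$ is integrable, so $\EE[L_S]\to\EE[L_0]$. By \eqref{eq:first}, we get $\frac12\leq(Cp^{1/2}+\nu_N)\cE(g)^{1/2}$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:quant}]
It suffices to treat small $\tau$. Choose $N$ with $\tau_{N+2}<\tau\leq\tau_{N+1}$, and apply Proposition \ref{prop:window} to the open $1/j$-neighborhood $G_j$ of $A$, for large $j$. Part (a) implies $p'\leq C\,\mathrm C(G_j)+\nu_N$, and $p\leq p'+\nu_N$ by \eqref{eq:Xi}. As $j\to\infty$, compactness of $A$ and continuity of $h$ give $\mathrm C(G_j)\to\Cp(A)$ and $\PP\{h\text{ hits }G_j\}\to\PP\{h\text{ hits }A\}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

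We return to general coefficients and initial conditions, and begin with sets supported at one time.

\begin{lemma}\label{lem:fixed}
Let $t>0$ and let $K\subset C(\X;\Phi(\cO))$ be Borel. Then $\PP\{t<\zeta,\ h_t\in K\}>0$ if and only if $\mu(K)>0$.
\end{lemma}

\begin{proof}
Suppose that $\mu(K)=0$. Consider first regular coefficients and $h_0\sim\mu$. By Lemma \ref{lem:density}, the measure $\PP\{h_t\in\cdot\,,\ \Xi^N_t\leq1\}$ is absolutely continuous with respect to $\mu$ when $t\leq\tau_N$. This extends to all $t$ by induction, using the Markov property at the multiples of $\tau_N$. Letting $N\to\infty$ in \eqref{eq:Xi}, we obtain $\PP\{h_t\in K\}=0$. By Lemma \ref{lem:equiv}, this holds for every initial condition. The general case follows by exhausting $\cO$ with compact boxes.

Suppose that $\mu(K)>0$. After shrinking $K$, we may assume that its elements take their values in a fixed compact subset of $\Phi(\cO')$, where $\cO'$ is the interior of a compact box in $\cO$. Consider a regularization on this box, with $h_0\sim\mu$. Applying \eqref{eq:first} to the function $1_K$ at time $\tau_N$ gives $\PP\{h_{\tau_N}\in K\}\geq\frac12\mu(K)-\nu_N$. By path continuity, for large $N$ there is positive probability that $h_{\tau_N}\in K$ and that $u$ stays in $\cO'$ during $[0,\tau_N]$. So, from some initial condition, the original process is in $K$ at time $\tau_N$ with positive probability. Lemma \ref{lem:equiv} completes the proof.
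\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We first prove (b) for regular coefficients. Let $A\subset\,]0,t_*[\,\times\cC$ be compact. By Lemma \ref{lem:fixed} and the Markov property, polarity of $A$ does not depend on the initial law, so we take $h_0\sim\mu$. For a set $G$ and an integer $k\geq0$, write
\[
G^{(k)}=\{(s,z):\ 0<s\leq\tau_N,\ (k\tau_N+s,z)\in G\}.
\]
Energy is invariant under time shifts, so $\mathrm C(G^{(k)})\leq\mathrm C(G)$.

Suppose that $\Cp(A)=0$. Proposition \ref{prop:window}(a) shows that $\PP\{h\text{ hits }A^{(k)},\ \Xi^N_{\tau_N}\leq1\}=0$ for every $k$. By Lemma \ref{lem:fixed} and the Markov property at the times $k\tau_N$, we get $\PP\{h\text{ hits }A,\ \Xi^N_{t_*}\leq1\}=0$. Letting $N\to\infty$ shows that $A$ is polar.

Suppose that $\Cp(A)=c>0$, and let $G_j$ be the open $1/j$-neighborhood of $A$, with $j$ large. There is a family of mass $1$ and energy at most $2/c$ carried by $G_j$. Its restriction to some interval $]k\tau_N,(k+1)\tau_N]$ has mass at least $\tau_N/t_*$ and energy at most $2/c$. For this $k$,
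\[
\mathrm C(G_j^{(k)})\geq\frac{c\,\tau_N^2}{2t_*^2}.
\]
Fix $N$ so large that the right-hand side exceeds twice the quantity $\nu_N$ in Proposition \ref{prop:window}(b), and that $A\subset\,]2\tau_N,\infty[\,\times\cC$. Along a subsequence of $j$, the integer $k\geq1$ is constant, and the probability of hitting $G_j^{(k)}$ is bounded away from zero. By compactness and continuity,
\[
\PP\{(k\tau_N+s,h_s)\in A\text{ for some }s\in[0,\tau_N]\}>0 .
\]
The law of $h_{k\tau_N}$ is equivalent to $\mu$, so $A$ is not polar.

Now let the coefficients be general. If $\Cp(A)=0$, then $A$ is polar for every regularization, and hence for $h$. If $\Cp(A)>0$, choose a compact box with interior $\cO'$ such that all profiles occurring in $A$ take their values in $\Phi(\cO')$. A regularization on this box hits $A$ with positive probability. By continuity, there is a rational $a>0$ such that, with positive probability, it hits $A$ at some time $t>a$ while $u$ stays in $\cO'$ during $[a,t]$. By Lemma \ref{lem:fixed}, the set of profiles $h_a$ from which this has positive probability is charged by $\mu$, and then also by the law of the original process at time $a$. Hence $A$ is not polar. This proves (b).

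Finally, let $A$ be analytic and not polar. By the measurable selection theorem, there is a random time $S$ such that $(S,h_S)\in A$ with positive probability. By inner regularity of the law of $(S,h_S)$, some compact subset of $A$ is not polar. Thus $A$ is polar for $h$ if and only if all its compact subsets have capacity zero. This criterion also applies to $v$, which is the case $\sigma_i\equiv1$, $b=\bar b=0$. This proves (a).
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:kak}]
Theorem \ref{th:main} applies to $Z$, which is the case $\sigma_i\equiv1$, $b(u)=-u/2$, $\bar b=0$. This process is the diffusion associated with the quasi-regular Dirichlet form $\frac12\int\|DF\|^2d\mu$ on $\mathbb D$. A Borel set is a.s.\ never visited by the stationary process if and only if its capacity is zero; see \cite[Chapter IV]{MR92}. Taking $A=\,]0,\infty[\,\times\Phi(K)$ proves (a).

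For (b), let $R_\alpha$ be the range of an independent stable subordinator of index $\alpha\in\,]0,1[$. A Borel subset of $]0,\infty[$ meets $R_\alpha$ with positive probability if its Hausdorff dimension exceeds $1-\alpha$, and with probability zero if its dimension is less than $1-\alpha$; see \cite{Haw71}. Condition on $R_\alpha$ and apply Theorem \ref{th:main} to $(R_\alpha\setminus\{0\})\times\Phi(K)$. We find that one of the two sets of times meets $R_\alpha$ with positive probability if and only if the other does. Since $\alpha$ is arbitrary, (b) follows from Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fd}]
Each event is the event of hitting an analytic subset of $]0,\infty[\,\times\cC$. The map $\Phi$ is one-to-one, and it commutes with componentwise suprema because each $\Phi_i$ is increasing. Theorem \ref{th:main}(a) therefore reduces all the statements to $v$. For the linear system on the line, Mueller and Tribe \cite{MT02} proved that points are hit if and only if $d<6$, and that double points with a common time exist if and only if $d<8$. These results carry over to $v$, because its law on a compact rectangle at positive times, based on a proper arc of the circle or on an interior interval, is equivalent to that of the solution on the line; see \cite[Corollary 4]{MT02}.
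\end{proof}

\begin{remark}
The drifts $b$ and $\bar b$ may couple the components in any way, since they enter \eqref{eq:expansion} only through the remainder. The diagonal form of the noise coefficient is used twice: to define $\Phi$, and to make the operator \eqref{eq:B} antisymmetric with the leading term \eqref{eq:main}. We make no claim for general matrix-valued $\sigma$, for Dirichlet boundary conditions, or for the equation on the whole line.
\end{remark}

\begin{small}
\begin{thebibliography}{99}

\bibitem{ATW06} M. Arnaudon, A. Thalmaier and F.-Y. Wang. Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. \emph{Bull. Sci. Math.} 130 (2006), 223--233.

\bibitem{BPP95} I. Benjamini, R. Pemantle and Y. Peres. Martin capacity for Markov chains. \emph{Ann. Probab.} 23 (1995), 1332--1346.

\bibitem{BG97} L. Bertini and G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183 (1997), 571--607.

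\bibitem{DKN07} R. C. Dalang, D. Khoshnevisan and E. Nualart. Hitting probabilities for systems of non-linear stochastic heat equations with additive noise. \emph{ALEA} 3 (2007), 231--271.

\bibitem{DKN09} R. C. Dalang, D. Khoshnevisan and E. Nualart. Hitting probabilities for systems of non-linear stochastic heat equations with multiplicative noise. \emph{Probab. Theory Related Fields} 144 (2009); arXiv:0704.1312.

\bibitem{DMX21} R. C. Dalang, C. Mueller and Y. Xiao. Polarity of almost all points for systems of non-linear stochastic heat equations in the critical dimension. \emph{Ann. Probab.} 49 (2021); arXiv:2002.08212.

\bibitem{DNP25} R. C. Dalang, D. Nualart and F. Pu. Sharp upper bounds on hitting probabilities for the solution to the stochastic heat equation on the line. arXiv:2508.11859.

\bibitem{DP18} R. C. Dalang and F. Pu. On the density of the supremum of the solution to the linear stochastic heat equation. arXiv:1812.05310.

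\bibitem{DP21} R. C. Dalang and F. Pu. Optimal lower bounds on hitting probabilities for non-linear systems of stochastic fractional heat equations. arXiv:1810.05386.

\bibitem{FKM15} M. Foondun, D. Khoshnevisan and P. Mahboubi. Analysis of the gradient of the solution to a stochastic heat equation via fractional Brownian motion. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 3 (2015), 133--158.

\bibitem{GK26} Y. Gu and T. Komorowski. The Gaussian structure of a perturbed KPZ. arXiv:2606.07353.

\bibitem{GP20} M. Gubinelli and N. Perkowski. The infinitesimal generator of the stochastic Burgers equation. \emph{Probab. Theory Related Fields} 178 (2020), 1067--1124.

\bibitem{HP15} M. Hairer and \'E. Pardoux. A Wong--Zakai theorem for stochastic PDEs. \emph{J. Math. Soc. Japan} 67 (2015), 1551--1604.

\bibitem{Haw71} J. Hawkes. On the Hausdorff dimension of the intersection of the range of a stable process with a Borel set. \emph{Z. Wahrsch. Verw. Gebiete} 19 (1971), 90--102.

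\bibitem{KSTZ26} G. Karali, A. Stavrianidi, K. Tzirakis and P. Zoubouloglou. On the density of the supremum of nonlinear SPDEs. arXiv:2603.12186.

\bibitem{MR92} Z.-M. Ma and M. R\"ockner. \emph{Introduction to the Theory of (Non-Symmetric) Dirichlet Forms.} Springer, 1992.

\bibitem{MRS22} J. C. Mattingly, M. Romito and L. Su. The Gaussian structure of the singular stochastic Burgers equation. \emph{Forum Math. Sigma} 10 (2022).

\bibitem{MS05} J. C. Mattingly and T. M. Suidan. The small scales of the stochastic Navier--Stokes equations under rough forcing. \emph{J. Stat. Phys.} 118 (2005), 343--364.

\bibitem{MT02} C. Mueller and R. Tribe. Hitting properties of a random string. \emph{Electron. J. Probab.} 7 (2002), no. 10, 1--29.

\bibitem{Osa87} H. Osada. Diffusion processes with generators of generalized divergence form. \emph{J. Math. Kyoto Univ.} 27 (1987), 597--619.

\bibitem{PZ95} S. Peszat and J. Zabczyk. Strong Feller property and irreducibility for diffusions on Hilbert spaces. \emph{Ann. Probab.} 23 (1995), 157--172.

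\bibitem{TS26} P. Tassopoulos and S. Sarkar. The KPZ fixed point and Brownian motion share the same null sets. arXiv:2604.03358.

\bibitem{Wal86} J. B. Walsh. An introduction to stochastic partial differential equations. In \emph{\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180, Springer, 1986, 265--439.

\end{thebibliography}
\end{small}
\end{document}
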